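\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Avg}{\mathop{\mathrm{Avg}}}

\title[Rational points on all curves of genus $g$]{The average number of rational points on curves of genus $g$ is at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $g\geq 2$, and order \emph{all} curves of genus $g$ over $\Q$ by exponential Faltings height. We prove that the average number of rational points is asymptotically at most $1$. More precisely, among curves of height at most $X$, the average number of rational points other than hyperelliptic Weierstrass points is $X^{-2/(g(g+1))+o(1)}$.

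The Diophantine input is the uniform Bombieri--Lang theorem of Alp\"oge et al. Since no parametrization of the curves is available, we must control every subvariety of the moduli space. We do this by proving an inequality for subsheaves of the logarithmic tangent bundle of $\Mbar_g$, using Bogomolov's inequality with parabolic weights along the nodal fibres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1915 Severi suggested that the general curve of any given genus could be written down with freely varying parameters. Harris and Mumford \cite{HM} showed in 1982 that this is false: for large odd $g$ the moduli space is of general type. This leaves the arithmetic statistician in an awkward position. Theorems about the rational points of a random curve begin by choosing random coefficients in an equation, and for curves of genus $g$ there is no such equation.

The question still makes sense. How many rational points does a curve of genus $g$ have, on average?

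Fix $g\geq 2$. Let $\F_g$ be the set of $\Q$-isomorphism classes of smooth, projective, geometrically connected curves of genus $g$ over $\Q$. Let $H(C)$ be the exponential of the Faltings height of the Jacobian of $C$ over $\Q$ (the height of the N\'eron model, not the stable height). Write $\F_g^{\leq X}$ for the finite set of curves with $H(C)\leq X$, and $\Avg_{\F_g^{\leq X}}$ for the average over it. Call a rational point \emph{expected} if it is a Weierstrass point of a hyperelliptic curve, and \emph{unexpected} otherwise.

\begin{thm}\label{main}
For every $g\geq 2$,
$$\limsup_{X\to\infty}\ \Avg_{\F_g^{\leq X}}\big(\#C(\Q)\big)\leq 1.$$
Moreover the average number of unexpected rational points, and the proportion of curves having more than one rational point, are both
$$X^{-\frac{2}{g(g+1)}+o(1)}.$$
\end{thm}

We will determine the exponents of the numerator and the denominator separately. Put
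$$\alpha_g:=4+\frac6g,\qquad \alpha_g':=4+\frac6g-\frac{2}{g(g+1)}.$$

\begin{thm}\label{counts}
We have $X^{\alpha_g}\ll\#\F_g^{\leq X}\ll_\eps X^{\alpha_g+\eps}$. The number of curves in $\F_g^{\leq X}$ having an unexpected rational point, and the number having more than one rational point, are both $\gg X^{\alpha'_g}$ and $\ll_\eps X^{\alpha_g'+\eps}$.
\end{thm}

Expected points have to be set aside in the second assertion of Theorem \ref{main}, because $\gg X^{\alpha_g}$ curves have one. We believe that the average of $\#C(\Q)$ tends to a limit strictly between $0$ and $1$. We do not prove this, as our upper bounds lose a factor $X^\eps$.

\section{Notation, previous results, and outline of the argument}

\subsection{Notation.}
Implied constants may depend on $g$, and $X$ is large. On the stack $\Mbar_g$ we write $\E$ for the Hodge bundle, $\lambda:=\det\E$, and $\delta=\delta_0+\delta_+$ for the boundary, where $\delta_0$ counts nonseparating nodes and $\delta_+$ separating ones. Pullbacks keep the same names. Recall that $\E$ is nef, that $\lambda$ is big on every subvariety meeting $\M_g$, and that $12\lambda-\delta$ is ample \cite{CH}.

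Let $\Omega$ be a nonzero rational $m$-canonical form on a variety in characteristic zero, and let $v$ be a divisorial valuation with value group $\Z$. The \emph{log order} of $\Omega$ is
$$a_v(\Omega):=1+\frac{\mathrm{ord}_v(\Omega)}{m},$$
and we set $a_{cv}:=c\,a_v$ for $c>0$. So, for $v$ with value group $\Z$, the form is regular at $v$ exactly when $a_v\geq1$. The log order is unchanged if we pull back to a finite extension and extend $v$ without rescaling. Also $a_v(h\cdot d\log h_1\wedge\dots\wedge d\log h_n)\geq v(h)$.

\subsection{Previous results.}
Alp\"oge \cite{Alp} proved that the average of $\#C(\Q)$ is finite for genus two curves with a marked Weierstrass point, ordered by the size of their coefficients. His proof combines the $2$-Selmer average of Bhargava--Gross \cite{BG} with a bound for the non-small points which is exponential in the rank. Bounds exponential in the rank were later proved for all curves by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Ku}. For hyperelliptic equations ordered by coefficients, Poonen--Stoll \cite{PS} and Bhargava \cite{Bh} showed that the proportion with a nonobvious point tends to zero as the genus grows, and Stoll \cite{St} predicted the rate of decay with the height in genus two.

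Caporaso--Harris--Mazur \cite{CHM} showed that the Bombieri--Lang conjecture implies $\#C(\Q)\ll1$. That conjecture has recently been proved, in the following uniform form.

\begin{thm}[Alp\"oge et al.\ \cite{UBL}]\label{BL}
For each $d$ there is a $C_d$ with the following property. If $n\leq d$ and $V\subseteq\A^n_{\overline\Q}$ is cut out by polynomials of degree at most $d$, then $V\cap\Q^n$ is covered by at most $C_d$ irreducible closed subsets of $V$, each cut out by polynomials of degree at most $C_d$, and each either a point or a positive-dimensional variety not of general type.
\end{thm}

We take the statement from Ben-Porath \cite[Theorem 2.16]{BP}. According to \cite[Remark 2.17]{BP}, the proof is at present available as a Lean formalization. We use it as a black box, and Theorems \ref{main} and \ref{counts} depend on it. Sections \ref{hyp} and \ref{nonhyp} do not.

Applied to tricanonical curves, Theorem \ref{BL} gives
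\begin{equation}\label{uniform}
\#C(\Q)\ll1\qquad(C\in\F_g).
\end{equation}
So the average in Theorem \ref{main} is bounded by some constant. To say more one must count curves. For elliptic curves ordered by Faltings height this was done by Hortsch \cite{Ho}. In general it is an instance of the Batyrev--Manin problem for stacks, as posed by Ellenberg--Satriano--Zureick-Brown \cite{ESZB}.

\subsection{Outline of the argument.}
Ben-Porath \cite{BP} counts integer points in a box on a variety by cutting it with enough linear forms that the slices have general type, and then applying Theorem \ref{BL}. He also improves his exponents by adding auxiliary variables. We use both ideas. We slice a high power of the variety, which removes the loss from rounding the number of cuts to an integer. Our coordinates are values of modular forms, and our auxiliary variable is a vector in the Lie algebra of the N\'eron model. This vector distinguishes twists and accounts for the primes of additive reduction.

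The method leaves exceptional subvarieties about which we know nothing. We therefore need pluricanonical forms on \emph{every} subvariety $\Y$ of the moduli space. Let $D$ be the boundary of $\Y$, and let $\Theta\subseteq D$ be the part along which the curve acquires one nonseparating node, transversally. The main geometric statement is that $K_\Y+D-\gamma\Theta$ is pseudoeffective for a $\gamma$ just below $\frac12$. We need $\gamma$ precisely, since $\alpha_g-\alpha'_g$ is so small.

For hyperelliptic curves we write forms down in terms of the branch points. For the other curves we restrict the tangent bundle of $\Y$ to a test curve, form the Kodaira--Spencer extension on the corresponding fibred surface, and apply Bogomolov's inequality after a fractional modification along the nodal fibres. The relative use of Bogomolov's inequality follows Moriwaki \cite{Mo}. The extension may be unstable on the fibres. We handle this with Lemma \ref{sub}, which is in the spirit of the approach to Reider's theorem through stability conditions \cite{AB}.

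\section{The partition}\label{partition}

Put $N:=2g+2$. We will count four kinds of objects, each with its own constant $\theta$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|l|l}
 & objects & $\theta$\\ \hline
I & hyperelliptic curves & $\frac12+\frac1{N-1}$\\
II & hyperelliptic curves with a non-Weierstrass point & $\frac12+\frac1N$\\
III & hyperelliptic curves with two distinct Weierstrass points & $\frac12$\\
IV & non-hyperelliptic curves & $\frac12+\frac1N$ if $g\geq4$; $\frac{16}{25}$ if $g=3$
\end{tabular}
\end{center}
Put $(s_0,s_1):=(8+\frac4g,\,4-\frac4g)$, except that $(s_0,s_1):=(9,3)$ in case IV with $g=3$. In all cases
\begin{equation}\label{constants}
\theta\geq\tfrac12,\qquad s_0\geq8,\qquad s_1\geq2,\qquad s_0+s_1=12.
\end{equation}
The product $\theta s_0$ equals $\alpha_g$ in case I and is at most $\alpha_g'$ in the other cases.

Let $\M$ be the moduli stack of one of these kinds of objects. It is locally closed in the $n$-th fibre power of the universal curve over $\Mbar_g$, for $n=0$, $1$ or $2$. By a \emph{model} of an integral closed substack of $\M_\C$ we mean a projective resolution $\Y$ of its closure on which $D:=\delta_{\mathrm{red}}$ has simple normal crossings. Thus $\Y$ is a smooth Deligne--Mumford stack, and $\Y\to\Mbar_g$ is representable and projective. Let $\Theta$ be the sum of the components of $D$ which have multiplicity one in $\delta_0$ and zero in $\delta_+$.

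On every model,
\begin{equation}\label{moriwaki}
s_0\lambda-\delta_0-s_1\delta_+\ \text{ is pseudoeffective.}
\end{equation}
This follows from Moriwaki's theorem \cite{Mo} that $(8g+4)\lambda-g\delta_0-\sum_{i\geq1}4i(g-i)\delta_i$ is weakly positive over $\M_g$. In the exceptional case it holds because $9\lambda-\delta_0-3\delta_1$ is the class of the hyperelliptic divisor.

\begin{prop}\label{geometry}
On every model, $K_\Y+D-(1-\theta)\Theta$ is pseudoeffective.
\end{prop}

\begin{prop}\label{arithmetic}
The number of isomorphism classes of objects of $\M(\Q)$ whose curve has $H(C)\leq X$ is $\ll_\eps X^{\theta s_0+\eps}$.
\end{prop}

\section{Proof of Theorem \ref{main}}

\subsection{Hyperelliptic curves.}\label{hyp}

\begin{proof}[Proof of Proposition \ref{geometry} in cases I, II and III]
Let $\tilde\Y\to\Y$ be a connected Galois cover ordering the branch points $x_1,\dots,x_N\in\PP^1$, with group $G\subseteq S_N$. In case II let $x_0\in\PP^1$ be the image of the marked point. Let $v$ be a valuation of $\tilde\Y$ extending the normalized valuation of a prime divisor $E$ of $\Y$. It suffices to find a finite list of nonzero top-degree forms on $\tilde\Y$ whose average log order at every such $v$ is
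\begin{equation}\label{goal}
\geq0\ \text{ if }E\subseteq D,\qquad\geq1-\theta\ \text{ if }E\subseteq\Theta,\qquad\geq1\ \text{ if }E\not\subseteq D.
\end{equation}
Indeed the product of all their conjugates is then a section of a multiple of $K_\Y+D-(1-\theta)\Theta$. Our forms will be logarithmic, so the first condition is automatic.

If $E\not\subseteq D$, then the branch points stay distinct at $v$, the cover is unramified, and a regular form has $a_v\geq1$. If $E\subseteq\Theta$, then exactly one pair collides, with $v(x_i-x_j)=\frac12$. The inertia group is generated by $(i\,j)$, and a regular form has $a_v\geq\frac12$. In either situation $x_0$ may also meet one branch point $x_k$. This is not one of the colliding pair, because a section of a regular model avoids the node. Since $x-x_k$ vanishes doubly along the Weierstrass section, we then have $v(x_0-x_k)\geq2$.

The inertial transpositions over $\Theta$ generate a product of symmetric groups. Call its orbits \emph{blocks}.

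\smallskip
\emph{First suppose that some union $B$ of blocks has $2\leq\#B\leq N-2$.} This always holds in case III. Consider the cross-ratios
$$\frac{(x_a-x_c)(x_b-x_d)}{(x_a-x_d)(x_b-x_c)}\qquad(a,b\in B,\quad c,d\notin B).$$
They are units at $v$ if $E\subseteq\Theta$ or $E\not\subseteq D$. They determine the configurations indexed by $B\cup\{c,d\}$ and by $B^c\cup\{a,b\}$, and hence the point of $\M_{0,N}$. Choose a transcendence basis among them, and let $\Omega_0$ be the wedge of its logarithmic differentials. If $\Omega_0$ has top degree, it satisfies \eqref{goal} with $\theta=\frac12$.

Otherwise we are in case II and $x_0$ moves freely. For each pair $a\neq b$ in $\{1,\dots,N\}$ take
$$\Omega_0\wedge d\log\frac{x_0-x_a}{x_0-x_b}.$$
Here we may use any coordinate on $\PP^1$ defined in terms of the branch points, since $\Omega_0$ kills the differentials of all functions of their moduli. If $x_0$ meets no branch point, these forms are regular at $v$. If $x_0$ meets $x_k$, each form with $k\notin\{a,b\}$ is a regular multiple of $(x_0-x_k)\,\Omega_0\wedge d\log(x_0-x_k)$. The average log order is then at least $2(1-\frac2N)\geq1$. So \eqref{goal} again holds with $\theta=\frac12$.

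\smallskip
\emph{Otherwise there is a block $B$ of size $b\geq N-1$}, and $G\supseteq\mathrm{Sym}(B)$. Call a set $I$ of indices a \emph{basis} if $\tilde\Y\dashrightarrow\M_{0,I}$ is dominant and generically finite. These are the transcendence bases among the coordinates $x_i$ on the corresponding $\mathrm{PGL}_2$-invariant subvariety of a power of $\PP^1$. Any three indices are independent.

Extend $\{1,\dots,N\}-B$ to a maximal independent subset of $\{1,\dots,N\}$, and then to a basis $I$. In case II we may arrange that $I\neq\{1,\dots,N\}$. For if equality holds, the minimal dependent set containing $0$ has at least four elements, so we may exchange an element of $B$ for $0$. Since $\Theta\neq\emptyset$ the curve varies in moduli, and so $\#I\geq5$ whenever $0\in I$.

For each cyclic ordering $\tau$ of $I$, the form $\prod_{i\in I}dx_i/(x_i-x_{\tau(i)})$, divided by the invariant form on $\mathrm{PGL}_2$, is a logarithmic top-degree form on $\Mbar_{0,I}$. (These are the cell forms of \cite{BCS}.) It has a pole along the divisor where two given points collide only if they are adjacent in $\tau$, which happens for a proportion $2/(\#I-1)$ of the orderings. Our list consists of these forms, for all $\tau$ and all $\mathrm{Sym}(B)$-translates of $I$.

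Let $E\subseteq\Theta$ or $E\not\subseteq D$, and average first over $\tau$. If $x_0$ meets $x_k$ and $0,k\in I$, the average is at least $2(1-2/(\#I-1))\geq1$. If not, but $I$ contains the colliding pair $\{i,j\}$, it is at least $\frac12-1/(\#I-1)$. In all remaining cases the forms are regular. This settles $E\not\subseteq D$. If $E\subseteq\Theta$, then $i,j\in B$. Putting $l:=\#(I\cap B)$ and averaging over translates, we get at least $\frac12-\rho$, where
$$\rho:=\frac{l(l-1)}{b(b-1)(\#I-1)}.$$
If $l<b=N$, then $\rho\leq\frac{l}{N(N-1)}\leq\frac1N$. If $l<b=N-1$, then $\#I-1\geq l$ and $\rho\leq\frac{N-3}{(N-1)(N-2)}\leq\frac1N$. If $l=b$, then $I\supseteq\{1,\dots,N\}$, so $\rho=\frac1{N-1}$ in case I and $\rho=\frac1N$ in case II.
\end{proof}

\subsection{Non-hyperelliptic curves.}\label{nonhyp}
Let $\pi:S\to\Gamma$ be a non-isotrivial, relatively minimal, semistable fibration of genus $g$ from a smooth complex projective surface to a curve. Let $F$ be the class of a fibre. The bundle $\omega:=\omega_{S/\Gamma}$ is nef, and $w:=\omega^2>0$. Let $Z$ be a finite set of points of $S$, each of which is the only node of an irreducible fibre $F_z$. Write $\nu:\tilde F_z\to F_z$ for the normalization.

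Slopes $\mu$, semistability and Harder--Narasimhan filtrations of torsion-free sheaves on a fibred surface always refer to the generic fibre. Filtrations are extended to the surface by saturation. For a divisor $M$ with $e:=M\cdot F>0$, put
$$\ell_M(G):=\frac1e\,c_1(G)\cdot\Big(M-\frac{M^2}{2e}F\Big).$$
This is additive in $G$, with $\ell_M(\OO(F))=1$ and $\ell_M(\OO(M))=M^2/2e$.

\subsubsection{Bogomolov's inequality with nodes.}
If $G$ is semistable of rank $r$, then $\ch_2(G)\leq c_1(G)^2/2r$. Indeed, otherwise Bogomolov's instability theorem \cite[Theorem 7.3.3]{HL} gives a subsheaf of larger slope on $F$. The class $M-(M^2/2e)F$ has square zero, so the Hodge index theorem gives $c_1(G)^2\leq2(c_1(G)\cdot F)\,\ell_M(G)$. Thus, on any smooth fibred surface,
\begin{equation}\label{bog}
\ch_2(G)\leq\mu(G)\,\ell_M(G)\qquad\text{for $G$ semistable.}
\end{equation}

\begin{lem}\label{parabolic}
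Let $G$ be a semistable torsion-free sheaf on $S$ admitting a nonzero map to $\nu_*\OO_{\tilde F_z}$ for $n$ different $z\in Z$. Then, for $0\leq\beta\leq1$,
$$\ch_2(G)-n\beta^2\leq\mu(G)\big(\ell_\omega(G)-n\beta\big).$$
\end{lem}

\begin{proof}
By continuity we may take $\beta=j/q$ rational. The image $Q$ of one of the given maps is torsion-free of rank one on $F_z$. So it is either a line bundle $L$ on $F_z$, or $\nu_*L$ for a line bundle $L$ on $\tilde F_z$. In both cases $\deg L\leq0$.

Let $\tau:\mathcal S\to S$ be the smooth root stack obtained by extracting $q$-th roots of the local branches of these fibres. Restricting $\tau^*Q$ to $\beta$ times each branch gives a quotient $Q_\beta$ of $\tau^*G$. Near a node with branches $x=0$ and $y=0$, it is $\OO/((xy)^\beta)$ in the first case and $\OO/(x^\beta)\oplus\OO/(y^\beta)$ in the second. We have $c_1(Q_\beta)=\beta F$. The normal bundles of $F_z$ and of $\tilde F_z\to S$ have degrees $0$ and $-2$. Hence $\ch_2(Q_\beta)$ is $\beta\deg L$ in the first case and $\beta\deg L+\beta^2$ in the second.

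So the kernel $G_\beta$ of the surjection $\tau^*G\to\bigoplus Q_\beta$ satisfies
$$c_1(G_\beta)=c_1(G)-n\beta F,\qquad\ch_2(G_\beta)\geq\ch_2(G)-n\beta^2.$$
It has the same generic fibre as $G$. Bogomolov's inequality holds for it, as we see by pulling its double dual back to a smooth projective surface generically finite over $\mathcal S$. (Semistability on curves is preserved by finite pullback in characteristic zero.) Conclude as for \eqref{bog}.
\end{proof}

\subsubsection{Destabilizing subsheaves.}

\begin{lem}\label{sub}
On a smooth projective fibred surface, let $M_0$ be a divisor and let $c\geq0$. Suppose that $(M_0-B)^2\leq2c$ for every divisor $B\geq0$ with $(M_0-B)\cdot F>0$. Let $U$ be a torsion-free sheaf with all slopes positive, and let $U\to\OO(M_0)$ be a map whose kernel has all slopes $\leq0$. Then $\ch_2(U)\leq c$.
\end{lem}

\begin{proof}
Take a counterexample of least rank, with kernel $K$. The map is nonzero. Its image agrees away from finitely many points with $\OO(M)$, where $M=M_0-B$ with $B\geq0$, and $e:=M\cdot F>0$. All slopes of $U$ are at most $e$. Write $\ell:=\ell_M$.

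Let $U_j$ be the Harder--Narasimhan filtration of $U$, with graded pieces $G_j$ of slopes $\mu_1>\mu_2>\cdots>0$. By minimality $\ch_2(U_j)\leq c$ whenever $U_j\neq U$. So every tail $\sum_{i\geq j}\ch_2(G_i)$ is positive. The numbers $1/\mu_i$ increase, so \eqref{bog} and partial summation give
$$\ell(U)\geq\sum_i\frac{\ch_2(G_i)}{\mu_i}\geq\frac{\ch_2(U)}{\mu_1}\geq\frac{\ch_2(U)}e.$$

Now let $K_j\neq0$ be a step of the filtration of $K$. The sheaf $U/K_j$ also satisfies the hypotheses, so by minimality $\ch_2(K_j)=\ch_2(U)-\ch_2(U/K_j)>0$. By \eqref{bog} the first slope of $K$ is therefore not zero. So the graded pieces $G_i'$ of $K$ have slopes $0>\mu'_1>\mu'_2>\cdots$. This time the numbers $1/|\mu'_i|$ decrease and the initial sums are positive, whence
$$\ell(K)\leq-\sum_i\frac{\ch_2(G_i')}{|\mu_i'|}\leq0.$$
Thus $\ch_2(U)\leq e\,\ell(U)\leq e\,\ell(\OO(M))=M^2/2\leq c$, a contradiction.
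\end{proof}

\begin{lem}\label{vanishing}
Let $Z'\subseteq Z$, let $0\leq\beta\leq\frac12$, and suppose $w\geq2\beta^2\#Z'$. Let $U$ be a vector bundle on $S$ with all slopes positive, and let $U\to\omega$ be a map vanishing on $Z'$ whose kernel has all slopes $\leq0$. Then $\ch_2(U)\leq\frac w2-\beta^2\#Z'$.
\end{lem}

\begin{proof}
Blow up $Z'$, with exceptional curves $E_z$. We check the hypothesis of Lemma \ref{sub} for $M_0:=\omega-\sum E_z$ and $c:=\frac w2-\beta^2\#Z'$. Let $B\geq0$ have $(M_0-B)\cdot F>0$, and let $A$ be its pushforward to $S$. Then
$$(M_0-B)^2\leq(\omega-A)^2-\#(Z'-A).$$
We may assume $(\omega-A)^2>0$. Then $\omega-A$ lies in the positive cone, so $0\leq\omega\cdot A<w$. By the Hodge index theorem, $A^2\leq(\omega\cdot A)^2/w\leq\omega\cdot A$, and so $(\omega-A)^2\leq w-\omega\cdot A$.

Let $A_0$ be the reduced horizontal part of $A$. For the same reason $A_0^2\leq\omega\cdot A_0$. The map $A_0\to\Gamma$ is not \'etale at any point of $Z$, since $d\pi$ vanishes there. Its different has degree $A_0^2+\omega\cdot A_0$. So $\#(Z'\cap A_0)\leq2\,\omega\cdot A_0$. Each fibre $F_z\subseteq A$ contributes at least $2g-2$ to $\omega\cdot A$, and hence $\#(Z'\cap A)\leq2\,\omega\cdot A$. Altogether $(M_0-B)^2\leq w-\frac12\#Z'\leq2c$.
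\end{proof}

\subsubsection{The main inequality.}
The pullback to $\Gamma$ of $T_{\Mbar_g}(-\log\delta)$ is $R^1\pi_*\omega^{-1}=(\pi_*\omega^{2})^\vee$. If $t$ is the smoothing parameter of a node $z\in Z$, then the value of $t\partial_t$ at $F_z$ is, up to a scalar, the evaluation of quadratic differentials at $z$. Call this vector $\mathrm{ev}_z$.

\begin{thm}\label{key}
Let $T$ be a vector bundle on $\Gamma$, and let $T\to R^1\pi_*\omega^{-1}$ be generically injective. Suppose that, for each $z\in Z$, the image of the fibre of $T$ at $\pi(z)$ contains $\mathrm{ev}_z$. If $0\leq\beta\leq\frac12$ and $w\geq2\beta^2\#Z$, then
$$-\deg T\geq\Big(\beta-\frac{\beta^2}{2g-2}\Big)\#Z.$$
\end{thm}

\begin{proof}
Since $\pi_*\omega^{-1}=0$, the given map defines an extension
$$0\to\pi^*T^\vee\to V\to\omega\to0,\qquad\ch_2(V)=\frac w2,\qquad\ell_\omega(V)=\frac{w}{4g-4}-\deg T.$$
The class $\mathrm{ev}_z\in H^1(F_z,\omega^{-1})$ is the pullback of the sequence $0\to\OO_{F_z}\to\nu_*\OO_{\tilde F_z}\to\C_z\to0$ along $\omega\to\omega|_z\cong\C_z$. So the hypothesis gives a surjection $\rho_z:V\to\nu_*\OO_{\tilde F_z}$ whose composite with $\nu_*\OO_{\tilde F_z}\to\C_z$ is $V\to\omega\to\C_z$.

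Let $V_j$ be the Harder--Narasimhan filtration of $V$, with graded pieces $G_j$ and slopes $\mu_1>\mu_2>\cdots$. Clearly $\mu_1\leq2g-2$. We claim that all the slopes are positive. On the generic fibre, let $Q\neq0$ be a semistable quotient of slope $\leq0$. It is not a quotient of $\omega$, so the image of $\pi^*T^\vee$ in $Q$ is nonzero. This image is globally generated, so semistability forces it to be a trivial subbundle, and forces $\deg Q=0$. The cokernel is a quotient bundle of $\omega$ of degree zero, hence vanishes. So $Q$ is a trivial quotient of $\pi^*T^\vee$ over which the extension splits, contradicting generic injectivity.

Assign each $z\in Z$ to the least $i$ with $\rho_z|_{V_i}\neq0$. Let $n_i$ be the number of points assigned to $i$, and put $c_i:=\ch_2(G_i)-n_i\beta^2$. By Lemma \ref{parabolic},
$$\ell_\omega(G_i)-n_i\beta\geq c_i/\mu_i.$$
If $z$ is assigned to an index greater than $j$, then $V_j\to\omega$ vanishes at $z$. Also $V_j$ is reflexive, hence locally free. So Lemma \ref{vanishing} gives, for every $j\geq0$,
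$$\sum_{i>j}c_i=\frac w2-\ch_2(V_j)-\beta^2\sum_{i>j}n_i\geq0.$$
By partial summation,
$$\frac{w}{4g-4}-\deg T-\beta\,\#Z\ \geq\ \sum_i\frac{c_i}{\mu_i}\ \geq\ \frac{1}{2g-2}\Big(\frac w2-\beta^2\#Z\Big).$$
The terms in $w$ cancel, and the theorem follows.
\end{proof}

\subsubsection{Choosing the weight.}

\begin{lem}\label{weight}
Suppose that the general fibre of $\pi$ is non-hyperelliptic, and let $\theta$ be as in case IV. Then there is a $\beta\in[0,\frac12]$ with $w\geq2\beta^2\deg\delta$ and $\beta-\frac{\beta^2}{2g-2}\geq1-\theta$.
\end{lem}

\begin{proof}
Write $\lambda$ and $\delta$ for their degrees on $\Gamma$, so that $12\lambda=w+\delta$. For $g=3$ we have $9\lambda\geq\delta$, so $w\geq\delta/3$. Taking $\beta^2=\frac16$ gives $0.366\ldots>\frac9{25}$. For $g=4$ and $5$, Konno \cite{Ko} proves $w\geq\frac{24}7\lambda$ and $w\geq\frac{40}{11}\lambda$ respectively. So we may take $\beta^2=\frac15$, which gives $0.413\ldots>\frac25$ and $0.422\ldots>\frac5{12}$.

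Let $g\geq6$. Let $m_1\geq\dots\geq m_g\geq0$ be the Harder--Narasimhan slopes of the bundle $\pi_*\omega$ on $\Gamma$, with multiplicity. Let $d_i$ be the least degree of the moving part of an $i$-dimensional space of differentials on the generic fibre. Xiao's inequality \cite[Lemma 2]{Xi} gives
$$w\geq\sum_{i<g}(d_i+d_{i+1})(m_i-m_{i+1})+2d_gm_g,\qquad w\geq(2g-2)(m_1+m_g).$$
Here $d_1=0$ and $d_g=2g-2$, while $d_i\geq2i-1$ for the other $i$ by Clifford's theorem. So
\begin{equation}\label{x1}
w\geq4\lambda-m_1+m_2-m_{g-1}-3m_g\geq4\lambda-m_1-3m_g.
\end{equation}

Next, the product of spaces of differentials of dimensions $i$ and $j$ has dimension at least $i+j-1$. So the first $2g-1$ slopes of $\pi_*\omega^2$ are at least $2m_1,m_1+m_2,2m_2,\dots,2m_g$. By Max Noether's theorem the other $g-2$ are at least $2m_g$. As $\deg\pi_*\omega^2=w+\lambda$, we get
\begin{equation}\label{x2}
w\geq3\lambda-m_1+(2g-5)m_g.
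\end{equation}
Averaging \eqref{x1} and \eqref{x2} with weights $\frac{g-2}{g-1}$ and $\frac1{g-1}$ gives
$$w\geq\frac{4g-5}{g-1}\lambda-(m_1+m_g)\geq\frac{4g-5}{g-1}\lambda-\frac w{2g-2}.$$
That is, $w\geq\frac{4g-5}{8g-1}\delta$. Take $\beta^2=\frac{4g-5}{16g-2}$. Then $\frac{\beta^2}{2g-2}<\frac1{8g}$, so it suffices that $\beta\geq\frac g{2g+2}+\frac1{8g}$. On squaring, this becomes $48g^4-256g^3-167g^2-6g+1\geq0$, which holds for $g\geq6$.
\end{proof}

\subsubsection{Concluding via the minimal model program.}

\begin{proof}[Proof of Proposition \ref{geometry} in case IV]
Put $\gamma:=1-\theta$, and suppose that $K_\Y+D-\gamma\Theta$ is not pseudoeffective. It is the pullback of $K_Y+\Delta$, where $Y$ is the coarse space. Here $Y$ is projective with quotient singularities, and $(Y,\Delta)$ is log canonical. Adding a sufficiently small ample class to $K_Y+\Delta$, we obtain the class of a klt pair which is still not pseudoeffective. By \cite[Corollary 1.3.3]{BCHM} there is a birational contraction $Y\dashrightarrow Y'$ to a Mori fibre space for this pair.

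A general complete intersection curve in a general fibre avoids any given subset of codimension two in $Y'$. It therefore lifts to a curve $\Gamma_0$ through a general point of $Y$, which meets the boundary transversally at general points of its components and has $(K_Y+\Delta)\cdot\Gamma_0<0$. The normalized preimage of $\Gamma_0$ in $\Y$ is a stacky curve transversal to $D$. Once a point is removed from a smooth stacky curve, it has a finite \'etale cover by a scheme \cite{BN}. Removing a point outside $D$ and then compactifying the cover, we obtain a smooth projective curve $\Gamma\to\Y$, transversal to $D$, with
$$(K_\Y+D-\gamma\Theta)\cdot\Gamma<0.$$

Let $S\to\Gamma$ be the corresponding semistable fibration. Let $Z$ be the set of nodes over $\Theta$, so that $\#Z=\Theta\cdot\Gamma\leq\deg\delta$, and let $T:=T_\Y(-\log D)|_\Gamma$. The differential of $\Y\to\Mbar_g$ is generically injective on $T$. Its image contains each $\mathrm{ev}_z$, because $\delta$ has multiplicity one along $\Theta$. By Theorem \ref{key} and Lemma \ref{weight},
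$$(K_\Y+D)\cdot\Gamma=-\deg T\geq\gamma\,\Theta\cdot\Gamma,$$
a contradiction.
\end{proof}

\subsection{Counting.}

\subsubsection{Slicing.}
In this subsection points count as varieties of general type. The first lemma is essentially \cite[Proposition 3.6]{BP}.

\begin{lem}\label{fibres}
Let $\psi:V\to W$ be a dominant morphism of irreducible $\Q$-varieties such that the components of the geometric generic fibre are of general type. Then there is a dense open $V^\circ\subseteq V$ on whose rational points $\psi$ has fibres of bounded size.
\end{lem}

\begin{proof}
Shrink $V$ and $W$ to be affine, and apply Theorem \ref{BL} to the fibres. The positive-dimensional subvarieties of fibres which have bounded degree and are not of general type form finitely many families. None of these dominates $V$, since a subvariety through a very general point of a variety of general type is of general type. Remove the closure of their union.
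\end{proof}

Let $\phi:V\to\A^n$ be a morphism from an irreducible complex variety. Choose a smooth projective model of $V$ on which $\phi$ extends to $\PP^n$, and on which the pullback $L$ of the hyperplane at infinity has normal crossings support. Say that $(V,\phi)$ has \emph{exponent less than $b$} if $K+L_{\mathrm{red}}+bL$ is big.

\begin{lem}\label{slices}
Suppose that $(V,\phi)$ has exponent less than $b>0$. Let $k\geq1$ and $r\geq kb+1$ be integers. Let $\psi:V^k\to\A^r$ be given by $r$ general linear forms in the $kn$ coordinates of $\phi^k$. Then the components of a general nonempty fibre of $\psi$ are of general type.
\end{lem}

\begin{proof}
Take the $k$-th power of the model, and resolve its map to $\PP^{kn}$ by blowing up at infinity. Let $L$ be the new divisor at infinity, and let $L_i$ be the pullbacks of the old ones. Then $L_i\leq L$. Logarithmic forms pull back to logarithmic forms, so $K+L_{\mathrm{red}}+b\sum L_i$ is big. Hence $K+rL$ is big.

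If $r$ is at most the dimension of the image of $\phi^k$, then by Bertini and adjunction $K+rL$ restricts to the canonical class of a general slice. This restriction is big on each component. If $r$ is larger, the general fibres of $\psi$ are those of $\phi^k$, on which $L$ is trivial, and the same conclusion holds.
\end{proof}

\subsubsection{Curves as integer points.}\label{points}
Fix a small rational $\eps>0$, and then a rational $\eta>0$ which is sufficiently small in terms of $\eps$ and $g$. We consider objects of $\M$ together with vectors
$$\xi\in\E^\vee,\qquad0\neq u\in\lambda^{-1}.$$
Automorphisms of a curve act faithfully on $\E^\vee$. So over each object the general $(\xi,u)$ has no automorphisms. The triples without automorphisms form a $\Q$-variety $\mathcal V$.

Put $A:=\lambda^{12}(-\delta)$. The class $\OO(1)+\eta A$ is ample on the bundle of lines in $\E^\vee$, and $2\lambda+\eta A$ is ample on $\Mbar_g$. Choose $j$ so divisible that $j$ times each class is a base point free line bundle. Bases of
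$$H^0(\Mbar_g,\mathrm{Sym}^j\E\otimes A^{\eta j})\qquad\text{and}\qquad H^0(\Mbar_g,\lambda^{2j}\otimes A^{\eta j}),$$
scaled so as to be defined over $\Z$, may be evaluated at $(\xi,u)$. This gives a morphism $\phi:\mathcal V\to\A^n$.

For $C\in\F_g^{\leq X}$, let $\Lambda$ be the Lie algebra of the N\'eron model of the Jacobian, with the Hodge norm. Let $u_0$ generate $\det\Lambda$. By the definition of the Faltings height, $\Lambda$ has covolume $\|u_0\|\asymp H(C)$.

If $\xi\in\Lambda$ and $u\in\Z u_0$, then the coordinates of $\phi$ are integers. Indeed, over a field of semistable reduction, the N\'eron mapping property sends $\Lambda$ into the Lie algebra of the semiabelian model. Our sections vanish on $\delta$, and the Hodge metric has only logarithmic growth there, so they have bounded norm. Hence the two kinds of coordinates are
\begin{equation}\label{size}
\ll\|\xi\|^j\|u\|^{12\eta j}\qquad\text{and}\qquad\ll\|u\|^{(2+12\eta)j}.
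\end{equation}

If $\xi\neq0$, some coordinate of the first kind is nonzero. So nonzero vectors of $\Lambda$ have norm $\gg X^{-12\eta}$. By Minkowski's second theorem, a reduced basis $e_1,\dots,e_g$ of $\Lambda$ has $\prod\|e_i\|\ll X$ and $\|e_i\|\ll X^{3/2}$. Given a constant $J$, call the set of
$$(\xi,u)=\Big(\sum n_ie_i,\ n_0u_0\Big),\qquad1\leq n_i\leq X^2/\|e_i\|,\quad1\leq n_0\leq J,$$
the \emph{box} of $C$. It has $\gg X^{2g-1}$ elements, and on it $\phi$ takes integer values of size $\ll_JX^{(2+12\eta)j}$.

\subsubsection{The exponent.}
We need a calculation of Reid--Tai type. As in \cite{HM}, the one troublesome case is an elliptic tail with an automorphism of order six.

\begin{lem}\label{age}
Let $\sigma\neq1$ be an automorphism of a stable curve in characteristic zero, with eigenvalues $e^{2\pi ic_1},\dots,e^{2\pi ic_g}$ on $H^0(\omega)$, where $0\leq c_i<1$. Put $c:=\sum c_i$. Either $c\geq\frac14$, or else $c=\frac16$, $\sigma$ has order six, and the curve has a separating node.
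\end{lem}

\begin{proof}
The action on $H^0(\omega)$ is faithful \cite[Theorem 1.13]{DM}. The eigenvalues, together with their complex conjugates, are those of an integer matrix. So if a primitive $n$-th root of unity occurs, with $n\geq2$, then $c\geq a/n$ for each $a\leq n/2$ prime to $n$. Unless $n=6$ there is such an $a\geq n/4$. Thus if $c<\frac14$, there is exactly one eigenvalue other than $1$, and $c=\frac16$, and $\sigma$ has order six.

In that case $\sigma$ acts trivially on the homology of the dual graph, which is a real representation. It also preserves each component of positive genus, since a cycle of $k>1$ such components would give a full coset of the $k$-th roots of unity as eigenvalues. So on one normalized component, of genus $h$, it has order divisible by six and quotient of genus $h-1$. Riemann--Hurwitz forces $h=1$, and then $\sigma$ has exactly one fixed point there.

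Suppose a node on this component were nonseparating. It would lie on a simple oriented circuit of the dual graph, which $\sigma$ preserves. Then $\sigma$ would fix the two points at which the circuit enters and leaves the component, which is impossible. Since $g\geq2$, the component does contain a node.
\end{proof}

\begin{lem}\label{exponent}
Let $V$ be the part of $\mathcal V_\C$ above an integral closed substack of $\M_\C$. Put $a:=\theta s_0+13\eps$ and $b:=\frac{a-1}2+g$. Then $(V,\phi)$ has exponent less than $(b+\eps)/j$.
\end{lem}

\begin{proof}
Let $\Y$ be a model, and put
$$R:=(1-\theta)\Theta+\theta\delta_0+\theta s_1\delta_+.$$
By \eqref{constants}, $R\geq D$. By Proposition \ref{geometry} and \eqref{moriwaki}, the class $K_\Y+D-R+t\lambda$ is pseudoeffective for $t=\theta s_0$. It is big for large $t$, since the general fibre of $\Y$ over its image in $\Mbar_g$ is finite or a curve of genus $g$. So it is big for every $t>\theta s_0$, and therefore $K_\Y+D+a\lambda-R-\eps\delta$ is big.

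Take a nonzero section of a sufficiently divisible multiple of this class. For ease of notation, write it as a power of a section $f$ of $K_\Y+D+a\lambda$ vanishing on $R+\eps\delta$. A local frame of $\E^\vee$ gives coordinates $\xi_1,\dots,\xi_g,u$, and
$$\Omega:=u^{a-1}f\wedge\frac{du}u\wedge d\xi_1\wedge\dots\wedge d\xi_g$$
is independent of the frame. A power of it is a pluricanonical form on $V$.

Let $v$ be a divisorial valuation of $V$ with value group $\Z$. Pass to the strict henselization. After a minimal ramified extension, whose degree $e$ is $O(1)$, the curve has stable reduction and we get a map to $\Y$. A generator of inertia acts on the special fibre by an automorphism $\sigma$ of order $e$. Choose an \'etale local frame consisting of eigenvectors. After replacing $\sigma$ by a suitable generator, we have $v(\xi_i)\equiv c_i$ and $v(u)\equiv c\pmod\Z$, with $c_i$ and $c$ as in Lemma \ref{age}. Writing $\Omega$ in terms of logarithmic differentials gives
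\begin{equation}\label{order}
a_v(\Omega)\geq v(R)+\eps v(\delta)+(a-1)v(u)+\sum_iv(\xi_i).
\end{equation}
Put $v(\xi):=\min_iv(\xi_i)$, and let $jm$ be the least valuation of a coordinate of $\phi$. By base point freeness,
\begin{equation}\label{m}
m=\eta\big(12v(u)+v(\delta)\big)+\min\big(v(\xi),2v(u)\big).
\end{equation}
We claim that $a_v(\Omega)\geq bm$ if $m<0$, and that $a_v(\Omega)\geq1$ if $m\geq0$.

\emph{Suppose $m<0$.} By \eqref{m}, $v(\xi)\geq m-12\eta v(u)-\eta v(\delta)$ and $v(u)\geq\frac12(m-\eta v(\delta))$. Substituting these in turn into \eqref{order} gives
$$a_v(\Omega)\geq bm+(\eps-O(\eta))v(\delta)\geq bm.$$

\emph{Suppose $m\geq0$, but one of $v(\xi),v(u)$ is negative.} Put $t:=v(\delta)+\max(v(u),0)$. By \eqref{m}, both $v(\xi)$ and $v(u)$ are at least $-12\eta t$. One of them is at most $-1/e$, so $t\geq1/(12\eta e)$. Now \eqref{order} gives $a_v(\Omega)\geq(\eps-O(\eta))t\geq1$, since $\eta$ is small.

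\emph{Finally suppose $v(\xi),v(u)\geq0$.} If $e=1$, we have a map from the valuation ring to the total space of $\E^\vee\oplus\lambda^{-1}$ over $\Y$. There $\Omega$ is regular, because $R\geq D$ and $a\geq2$. So $a_v(\Omega)\geq1$. If $e>1$, then $\sum v(\xi_i)\geq c$, and we are done if $c\geq1$. If $c<1$, then also $v(u)\geq c$, so
$$a_v(\Omega)\geq v(R)+ac.$$
This suffices if $c\geq\frac14$, since $a\geq4$. In the remaining case Lemma \ref{age} gives $c=\frac16$ and $v(\delta_+)\geq\frac16$. Then $a_v(\Omega)\geq\theta(s_0+s_1)/6\geq1$, by \eqref{constants}.

The claim says that each $\Omega$ gives a section of a multiple of $K+L_{\mathrm{red}}+(b/j)L$. The ratios of these sections generate the function field of $\Y$, and $\phi$ is generically finite on the fibres of $V$ over $\Y$. So adding $(\eps/j)L$ gives a big class.
\end{proof}

\subsubsection{The induction.}

\begin{proof}[Proof of Proposition \ref{arithmetic}]
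Embed the coarse space $M$ of $\M$ in a projective space over $\Q$. For a closed $\Q$-subvariety $Y\subseteq M$, let $\Sigma(Y)$ be the set of isomorphism classes of objects over $\Q$ with $H(C)\leq X$ and moduli point in $Y$. We prove by induction on $\dim Y$ that
$$\#\Sigma(Y)\ll_{\eps,\deg Y}X^{\theta s_0+O(\eps)}.$$

We may take $Y$ geometrically irreducible. Indeed, the rational points of an irreducible variety which is not geometrically irreducible lie in a smaller subvariety of bounded degree. The $Y$ of given degree are the fibres $Y_t$, for $t\in W(\Q)$, of finitely many families. By Noetherian induction on $W$, we may assume that $W$ is irreducible, and may replace it by a dense open subset at will.

Let $V_t\subseteq\mathcal V$ lie above $Y_t$. Take $k\geq j/\eps$ and $r:=\lceil k(b+\eps)/j\rceil+1$. Apply Lemmas \ref{exponent} and \ref{slices} to the geometric generic fibre, using an embedding $\overline{\Q(W)}\subseteq\C$. We find $r$ linear forms with integer coefficients such that Lemma \ref{fibres} applies to the map $(t,\psi)$ on the total space of the $V_t^k$. Call the complement of the resulting open set \emph{exceptional}, and include in it the tuples with automorphisms.

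Let $Z_t\subseteq Y_t^k$ be the closed set over which every choice of vectors is exceptional. After shrinking $W$, it is a proper subset of bounded degree. Consider a $k$-tuple from $\Sigma(Y_t)$ whose moduli point is not in $Z_t$. Its exceptional choices of $(\xi_i,u_i)_{i\leq k}$ lie on a hypersurface of bounded degree. So, once $J$ and $X$ are large, at least half of the product of the $k$ boxes is non-exceptional. This gives $\gg X^{k(2g-1)}$ distinct non-exceptional rational points of $V_t^k$, since automorphism groups have bounded order. Each of these points determines the $k$-tuple of objects over $\Q$.

On all these points $\psi$ takes $\ll X^{(2+12\eta)jr}$ values, and each value is taken $O(1)$ times. Hence the number of $k$-tuples from $\Sigma(Y_t)$ lying outside $Z_t$ is
$$\ll X^{(2+12\eta)jr-k(2g-1)}\ll X^{k(\theta s_0+O(\eps))}.$$
If these are at least half of all $k$-tuples, take $k$-th roots.

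Otherwise choose a multihomogeneous form of bounded degree which vanishes on $Z_t$ but not on $Y_t^k$, and substitute random elements of $\Sigma(Y_t)$ for its arguments one at a time. At some step it becomes identically zero with probability at least $\frac1{2k}$. So at least a proportion $\frac1{2k}$ of $\Sigma(Y_t)$ lies over a single proper $\Q$-subvariety of $Y_t$ of bounded degree, and the induction hypothesis applies.
\end{proof}

\subsection{Lower bounds.}

\begin{lem}\label{lower}
There are $\gg X^{\alpha_g}$ curves in $\F_g^{\leq X}$ with an expected rational point, and $\gg X^{\alpha'_g}$ with at least two unexpected ones.
\end{lem}

\begin{proof}
Let $n=2g+1$ or $2g+2$. Consider the polynomials $f=x^n+a_2x^{n-2}+\dots+a_n\in\Z[x]$ with $a_3$ odd and prime to $a_2$, and with $T^{-n}f(Tx)$ in a fixed closed ball of separable real polynomials of this shape having $a_2a_3\neq0$. There are $\gg T^{(n+2)(n-1)/2}$ of them. The curve $C:y^2=f(x)$ together with a point at infinity determines $f$ up to $a_i\mapsto(\pm1)^ia_i$. So by \eqref{uniform} each curve arises $O(1)$ times.

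The Weierstrass model over $\Z$ has reduced fibres, so it is normal and is smooth outside a finite set. By the N\'eron mapping property, N\'eron differentials pull back to sections of its dualizing sheaf. They therefore lie in the $\Z$-span of the $x^{i-1}dx/2y$, for $1\leq i\leq g$. By scaling, the wedge of these forms has norm $\asymp T^{-g(n-g-1)/2}$. So $H(C)\ll T^{g(n-g-1)/2}$.

The resulting exponent $\frac{(n+2)(n-1)}{g(n-g-1)}$ is $\alpha_g$ for $n=2g+1$ and $\alpha_g'$ for $n=2g+2$. The points at infinity are as required.
\end{proof}

\subsection{Conclusion of the proof.}

\begin{proof}[Proof of Theorems \ref{main} and \ref{counts}]
Every curve is an object of kind I or IV. So $\#\F_g^{\leq X}\ll_\eps X^{\alpha_g+\eps}$ by Proposition \ref{arithmetic}. A curve with an unexpected rational point, or with more than one rational point, underlies an object over $\Q$ of kind II, III or IV. So there are $\ll_\eps X^{\alpha_g'+\eps}$ such curves. Together with Lemma \ref{lower}, this proves Theorem \ref{counts}.

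By \eqref{uniform}, these curves carry $X^{\alpha'_g+o(1)}$ rational points in all, of which $X^{\alpha'_g+o(1)}$ are unexpected. Dividing by $\#\F_g^{\leq X}=X^{\alpha_g+o(1)}$ gives the second assertion of Theorem \ref{main}. Every other curve has at most one rational point, and so
$$\Avg_{\F_g^{\leq X}}\big(\#C(\Q)\big)\leq1+O_\eps\Big(X^{-\frac2{g(g+1)}+\eps}\Big).$$
This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alp} L. Alp\"oge, \emph{The average number of rational points on genus two curves is bounded}, arXiv preprint, 2018.
\bibitem{UBL} L. Alp\"oge et al., \emph{Uniform Bombieri--Lang}, Lean formalization, as cited in \cite{BP}.
\bibitem{AB} D. Arcara and A. Bertram, \emph{Reider's theorem and Thaddeus pairs revisited}, in Grassmannians, moduli spaces and vector bundles, Clay Math. Proc. 14 (2011).
\bibitem{BN} K. Behrend and B. Noohi, \emph{Uniformization of Deligne--Mumford curves}, J. Reine Angew. Math. 599 (2006).
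\bibitem{BP} O. Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628.
\bibitem{Bh} M. Bhargava, \emph{Most hyperelliptic curves over $\Q$ have no rational points}, arXiv:1308.0395.
\bibitem{BG} M. Bhargava and B. Gross, \emph{The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}, arXiv:1208.1007.
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BCS} F. Brown, S. Carr and L. Schneps, \emph{The algebra of cell-zeta values}, Compos. Math. 146 (2010).
\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997).
\bibitem{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
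\bibitem{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).
\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).
\bibitem{ESZB} J. Ellenberg, M. Satriano and D. Zureick-Brown, \emph{Heights on stacks and a generalized Batyrev--Manin--Malle conjecture}, arXiv:2106.11340.
\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).
\bibitem{Ho} R. Hortsch, \emph{Counting elliptic curves of bounded Faltings height}, Acta Arith. 173 (2016).
\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem{Ko} K. Konno, \emph{Non-hyperelliptic fibrations of small genus and certain irregular canonical surfaces}, Ann. Scuola Norm. Sup. Pisa 20 (1993).
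\bibitem{Ku} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.
\bibitem{Mo} A. Moriwaki, \emph{Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves}, J. Amer. Math. Soc. 11 (1998).
\bibitem{PS} B. Poonen and M. Stoll, \emph{Most odd degree hyperelliptic curves have only one rational point}, Ann. of Math. 180 (2014).
\bibitem{St} M. Stoll, \emph{On the average number of rational points on curves of genus 2}, arXiv:0902.4165.
\bibitem{Xi} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987).
\end{thebibliography}

\end{document}
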